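\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[Rigidity of H\'enon maps]{Rigidity of H\'enon maps from a single horseshoe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polynomial automorphism of $\C^2$ whose Jacobian is not a root of unity is determined, up to iteration and polynomial conjugacy, by the marked multipliers of any one of its horseshoes. For an arbitrary Jacobian, a conjugacy between horseshoes is locally polynomial as soon as it is differentiable at one periodic point. As a consequence, two polynomial automorphisms of $\R^2$ with positive entropy are polynomially conjugate if they are $C^1$ conjugate. When they do not preserve area, a topological conjugacy respecting the Lyapunov exponents of the real saddles is enough. This establishes the rigidity in the real plane that Cantat and Dujardin expected.
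\end{abstract}

\maketitle

\section{Introduction and preliminaries}

The \textit{conjugacy problem} for polynomial automorphisms of the plane goes back to Friedland and Milnor \cite{FM}. It asks whether two automorphisms which are conjugate through a smooth or analytic change of variables must be conjugate through a polynomial one. The maps of interest are the \textbf{loxodromic} ones, that is, those conjugate to a composition of H\'enon maps
\[
e_j(x,y)=(y,P_j(y)-a_jx),\qquad \deg P_j\ge2,\quad a_j\neq0 .
\]
We say that such a composition is in \textit{H\'enon form}. Every automorphism with positive entropy is loxodromic, and a real one can be put in H\'enon form over $\R$ \cite{FM}. For holomorphic changes of variables the problem was solved by Cantat and Dujardin \cite[Theorem A]{CD1}.

\begin{theorem}\label{CD}
A biholomorphism of $\C^2$ which conjugates two loxodromic automorphisms is a polynomial automorphism.
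\end{theorem}

The real plane behaves differently. An orientation preserving automorphism of $\R^2$ without fixed points is real-analytically conjugate to a translation \cite{CL}, so the real analogue of Theorem \ref{CD} is false. After pointing this out, Cantat and Dujardin suggest in \cite[Section 3(b)]{CD1} that rigidity should reappear when the entropy on $\R^2$ is positive, for instance when all bounded complex orbits are real.

\subsection{Smooth conjugacies and multipliers}
Friedland and Milnor treated $C^1$ conjugacies of $\C^2$ in degree $2$ by computing the multipliers at the fixed points. Real-analytic conjugacies of $\C^2$ were treated in \cite{CD2}, assuming that some saddle has two non-real multipliers. More recently, it was shown in \cite{CD3} that the multipliers of all periodic orbits determine a complex H\'enon map of given degree up to finitely many choices. These results use all the complex periodic points, or a conjugacy on the whole of $\C^2$. A conjugacy on $\R^2$ gives much less, since most periodic points of a real map need not be real. What positive entropy does provide is a horseshoe \cite{Ka}, possibly a very thin one.

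\medskip

In one variable a repeller carries enough information. Sullivan \cite{Su} showed that a conjugacy between nonlinear conformal repellers which preserves multipliers is conformal. The theorems of Buff and Epstein \cite{BE}, Inou \cite{In}, and Ji and Xie \cite{JX} then turn local conjugacies into algebraic relations. In two variables both steps meet new obstacles. The multipliers of a horseshoe do not determine its geometry in general, as piecewise affine horseshoes show, and the one-variable continuation arguments rely on the uniformization theorem. The purpose of this paper is to overcome these obstacles for polynomial automorphisms.

\subsection{Green functions and horseshoes}
If $f$ is in H\'enon form and has degree $d$, then
\begin{equation}\label{form}
f(x,y)=(0,cy^d)+\cdots,\qquad f^{-1}(x,y)=(c'x^d,0)+\cdots,
\end{equation}
where $cc'\neq 0$ and the dots stand for terms of degree less than $d$. The Green functions $G^\pm=\lim d^{-n}\log^+\|f^{\pm n}\|$ are continuous and plurisubharmonic (psh). They are pluriharmonic on $U^\pm=\{G^\pm>0\}$, and they satisfy
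\[
G^\pm\circ f=d^{\pm1}G^\pm,\qquad \max(G^+,G^-)=\log^+\|\cdot\|+O(1),
\]
see \cite{BS}. In particular, $G^+$ does not vanish identically on a local unstable manifold of a saddle, since the global one is unbounded. The same holds for $G^-$ and stable manifolds.

\medskip

A \textbf{horseshoe} is an invariant Cantor set $\Lambda$ which is hyperbolic, topologically transitive and has local product structure. We denote its splitting by $E^u\oplus E^s$. We use the following standard facts \cite{KH}, together with their versions for $f^{-1}$.
\begin{enumerate}
\item[(H1)] The local unstable manifolds $\Delta^u(z)$, $z\in\Lambda$, vary continuously. They are the images of uniformly bi-Lipschitz holomorphic maps $\alpha_z:\D\to\C^2$ with $\alpha_z(0)=z$, and $f^{-1}\Delta^u(fz)\subset\alpha_z(r_0\D)$ for some $r_0<1$. If $z,w\in\Lambda$ are close, then $\Delta^u(z)\cap\Delta^s(w)$ is a single point, which lies in $\Lambda$.
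\item[(H2)] No $z\in\Lambda$ is isolated in $\Lambda\cap\Delta^u(z)$. Hence a holomorphic germ at $z$ which vanishes on $\Lambda$ vanishes on infinitely many accumulating discs, and so it is zero.
\item[(H3)] If $p\in\Lambda$ is fixed, the set $\Lambda_p=\Lambda\cap W^u(p)\cap W^s(p)$ is dense in $\Lambda$, and also in $\Lambda\cap\Delta^u(z)$ for $z\in\Lambda_p$. Moreover, some iterate of $f$ is conjugate on a subset of $\Lambda$ to the shift on $\{0,1\}^\Z$, with $p$ corresponding to the zero sequence.
\end{enumerate}
A periodic point is made into a fixed point by passing to an iterate and to the mixing component of $\Lambda$ containing it.

\subsection{Notation}
The following conventions hold throughout.
\begin{enumerate}
\item $f$ and $g$ are loxodromic automorphisms, $\Omega=dx\wedge dy$, and $J$ is the Jacobian of $f$. Objects attached to $g$ carry a prime or a subscript $g$.
\item $p$ is a saddle fixed point of $f$ with multipliers $|\mu|<1<|\lambda|$. Its invariant manifolds are parametrized by injective entire curves with
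\[
f(\sigma^u(t))=\sigma^u(\lambda t),\qquad f(\sigma^s(s))=\sigma^s(\mu s).
\]
\item If $q=\sigma^u(t)=\sigma^s(s)$ is a homoclinic point, $\Sigma_q$ is the closure of its orbit, and
\[
\cD(q)=\frac{\Omega(\dot\sigma^u(t),\dot\sigma^s(s))}{\Omega(\dot\sigma^u(0),\dot\sigma^s(0))}.
\]
This number is constant along the orbit of $q$. It is nonzero exactly when $q$ is transverse.
\end{enumerate}

\subsection{Main results}
Our main theorem follows from Propositions \ref{linear} and \ref{polynomial}.

\begin{theorem}\label{main}
Let $\Lambda,\Lambda'$ be horseshoes of polynomial automorphisms $f,g$ of $\C^2$, and let $h:\Lambda\to\Lambda'$ be a homeomorphism with $h\circ f=g\circ h$. Assume one of the following conditions:
\begin{enumerate}
\item[(i)] $J$ is not a root of unity, and $Df^n(z)$ and $Dg^n(h(z))$ have the same eigenvalues whenever $z\in\Lambda$ and $f^n(z)=z$.
\item[(ii)] There are a periodic point $p\in\Lambda$ and $A\in GL_2(\C)$ such that $h(z)=h(p)+A(z-p)+o(\|z-p\|)$ as $z\to p$ in $\Lambda$.
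\end{enumerate}
Then there are $k\ge1$ and a polynomial automorphism $H$ such that $H\circ f^k=g^k\circ H$ and $H=h$ on a non-empty open subset of $\Lambda$. If $\Lambda$ is mixing, then $H=h$ on $\Lambda$ and $H\circ f=g\circ H$.
\end{theorem}

Horseshoes are structurally stable, so some condition on $h$ is necessary. In the real plane we obtain the following result, in which no iterate is needed.

\begin{theorem}\label{real}
Let $f,g$ be polynomial automorphisms of $\R^2$, and assume that $f$ has positive entropy on some compact invariant subset of $\R^2$. Let $h$ be a homeomorphism of $\R^2$ with $h\circ f=g\circ h$. Assume one of the following conditions:
\begin{enumerate}
\item[(a)] $h$ is a $C^1$ diffeomorphism.
\item[(b)] $|J|\ne1$, and $h$ maps each real saddle periodic point of $f$ to a saddle of $g$ with the same two Lyapunov exponents.
\end{enumerate}
Then $f$ and $g$ are conjugate by a polynomial automorphism of $\R^2$. If $h$ is a real-analytic diffeomorphism, then $h$ itself is a polynomial automorphism.
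\end{theorem}

Neither maximal entropy nor hyperbolicity of the whole map is assumed, so the theorem applies to H\'enon maps with strange attractors.

\subsection{Summary}
Section \ref{leaves} collects three technical lemmas. In Section \ref{continuation} we continue a holomorphic conjugacy from one homoclinic orbit to $\C^2$, by means of $L^2$ estimates on its domain of existence. Section \ref{structures} shows that a horseshoe carries neither a holomorphic stable line field nor a holomorphic invariant connection. In Section \ref{multipliers} we see that these are the only obstructions to recovering a horseshoe from its multipliers, and we prove Theorem \ref{main}. Section \ref{realsection} deals with the real plane.

\section{Flows and leaves}\label{leaves}

Define holomorphic vector fields $\xi^\pm$ on $U^\pm$ by $\iota_{\xi^\pm}\Omega=\pm2\partial G^\pm$, and denote their flows by $\Phi_\pm^\tau$. The function $G^\pm$ is constant along $\Phi_\pm$. The orbits are the leaves of the foliations of Hubbard and Oberste-Vorth \cite{HO}.

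\begin{lemma}\label{flows}
Let $f$ be in H\'enon form. The fields $\xi^\pm$ are complete and do not vanish. In each cone $|x|\le M|y|$ one has $\xi^+=y^{-1}\partial_x+O(|y|^{-2})$ as $y\to\infty$. Moreover,
\begin{align}
\Phi_+^{\tau y^2}(x,y)&=(x+\tau y,y)+O(1), && |x|\le3|y|,\ |\tau|\le5,\ y\to\infty,\label{flow1}\\
G^-(\Phi_+^\tau z)&\le C(\log|\tau|)^2, && |\tau|\ge2,\label{flow2}
\end{align}
where $C$ is locally uniform in $z\in U^+$. The symmetric statements hold for $\xi^-$.
\end{lemma}

\begin{proof}
Telescoping with \eqref{form} gives $G^+=\log|y|+\mathrm{const}+O(1/|y|)$ in each cone. The Cauchy estimates yield the expansion of $\xi^+$, and integrating it yields \eqref{flow1}. Since $f^*\Omega=J\Omega$ and $G^+\circ f=dG^+$, we have
\[
f^n\circ\Phi_+^\tau=\Phi_+^{(J/d)^n\tau}\circ f^n .
\]
For $z\in U^+$, the point $f^n(z)=(x_n,y_n)$ satisfies $x_n/y_n\to0$ and $\log|y_n|=d^nG^+(z)+O(1)$. Hence $\xi^+(z)\ne0$, and $\Phi_+^\tau z$ is defined for $|\tau|\le T_n:=|d/J|^n|y_n|^2$. For these $\tau$ we have $G^-(\Phi_+^\tau z)=d^nG^-(f^n\Phi_+^\tau z)=O(d^{2n})$. As $\log T_n\sim2d^nG^+(z)$, completeness and \eqref{flow2} follow.
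\end{proof}

In the rest of the section, $p$ is a fixed point in a horseshoe $\Lambda$. The next lemma is a holomorphic version, for Cantor laminations, of Journ\'e's lemma \cite{Jo}; compare \cite{dlL,NT}.

\begin{lemma}\label{interpolation}
Let $B$ be a neighbourhood of $p$ and let $\phi:\Lambda_p\cap B\to\C$. Assume that, for every $z\in\Lambda_p\cap B$, the function $\phi$ extends holomorphically to $\Delta^u(z)\cap B$ and to $\Delta^s(z)\cap B$, with modulus at most $1$. Then there is a holomorphic germ at $p$ which agrees with $\phi$ on $\Lambda_p$.
\end{lemma}

\begin{proof}
Use the chart $(x,y)\mapsto\sigma^u(x)+\sigma^s(y)-p$, with the parametrizations rescaled so that $(10\D)^2$ is a small part of $B$.

\smallskip
\textit{Choice of the leaves.} In the shift of (H3), consider the sequence whose symbols at the places $0,-1,-2,\dots$ are the binary digits of $j\ge0$, all other symbols being $0$. After applying a fixed iterate, these sequences give points $(0,y_j)\in\Lambda_p$.

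If $2^k$ exactly divides $i-j$, the two sequences differ at the place $-k$. As $f^{-1}$ is Lipschitz on $\Lambda$, we get $|y_i-y_j|\ge c^{k+1}$ for a constant $c\in(0,1)$. For fixed $j<N$, the sum of these exponents over $i<N$, $i\ne j$, is at most $2N$. Iterating further, for every small $r$ we can arrange that
\[
|y_j|\le r,\qquad \prod_{i<N,\ i\ne j}|y_i-y_j|\ge(c_1r)^N\qquad(j<N),
\]
with $c_1$ independent of $r$.

The unstable discs through these points contain graphs $A_j=\{y=a_j(x)\}$ over $10\D$, with $|a_j|<1/2$. Distinct graphs are disjoint, and $a_0=0$. Thus $-\log|a_i-a_j|$ is positive and harmonic, and Harnack's inequality gives, on $\D$,
\[
|a_j|\le\rho:=r^{9/11},\qquad\prod_{i<N,\ i\ne j}|a_i-a_j|\ge\kappa^N,\quad\kappa:=(c_1r)^{11/9}.
\]
In the same way we obtain stable graphs $B_j=\{x=b_j(y)\}$ with the same bounds. Note that $\rho^2/\kappa\to0$ as $r\to0$. We may assume $\rho\le1/8$ and $\kappa\le1$.

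\smallskip
\textit{Interpolation on $2N$ leaves.} Put $P=\prod_{j<N}(y-a_j(x))$ and $Q=\prod_{j<N}(x-b_j(y))$. Lagrange interpolation in $y$ gives a holomorphic function $\phi_P$ on $\D^2$ which extends $\phi$ from $\{P=0\}$ and is bounded by $N(2/\kappa)^N$. Define $\phi_Q$ in the same way. The difference $\phi_P-\phi_Q$ vanishes at the points $A_i\cap B_j$, because they belong to $\Lambda_p$.

Consider $E=(\phi_P-\phi_Q)/(PQ)$ on $\{\rho<|x|,|y|<1\}$, and integrate $x^ky^lE$, with $k,l\ge0$, over the torus $|x|=|y|=1/2$. Integration in $y$ gives a sum of residues at $y=a_j(x)$. Each residue is holomorphic in $x\in\D$, since the zeros of $Q(x,a_j(x))$ are simple and are cancelled by the numerator. So the integral is zero.

It follows that the Laurent series of $E$ splits as $E_1+E_2$, where $E_1$ has no negative powers of $y$ and $E_2$ has no negative powers of $x$. Therefore
\[
\phi_N:=\phi_P-PQE_1=\phi_Q+PQE_2
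\]
is holomorphic on $\D^2$, and it extends $\phi$ from $\{PQ=0\}$. We have $8^{-N}\le|P|,|Q|\le1$ when $1/4\le|x|,|y|\le3/4$. The Cauchy estimates and the maximum principle then give $|\phi_N|\le(C_0/\kappa)^N$ for $|x|,|y|\le1/2$, with an absolute constant $C_0\ge1$.

\smallskip
\textit{Convergence.} The function $\phi_{N+1}-\phi_N$ is divisible by $PQ$. Applying the maximum principle to the quotient, we get
\[
|\phi_{N+1}-\phi_N|\le2(C_0/\kappa)^{N+1}64^N(3\rho)^{2N}\qquad\text{for }|x|,|y|\le2\rho.
\]
If $r$ is small, $\phi_N$ converges on this bidisc to a function $\phi_\infty$ which extends $\phi$ from every $B_j$.

Finally, let $z\in\Lambda_p$ be close to $p$. The disc $\Delta^u(z)$ meets the $B_j$ in infinitely many points of $\Lambda_p$ with $|x|\le\rho$. At these points $\phi_\infty$ agrees with the extension of $\phi$ to $\Delta^u(z)$. The identity theorem gives $\phi_\infty(z)=\phi(z)$.
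\end{proof}

\begin{remark}\label{transport}
Let $\phi$ be a line field, an affine connection or a map into $\C^2$, given at the points of $\Lambda_p$ and invariant there. For a map, invariance means $\phi\circ f=g\circ\phi$. If $\phi$ extends holomorphically near $p$, the dynamics transports this germ to an extension near each $q\in\Lambda_p$. Such extensions are unique by (H2) and (H3). Hence $\phi$ has an \textit{invariant} holomorphic extension near each $\Sigma_q$.
\end{remark}

The last lemma provides the bounds that Lemma \ref{interpolation} requires. Let $V$ be a finite-dimensional space, and let $M:\C^2\to\operatorname{End}V$ and $M_0:\C^2\to V$ be entire. For $S:\Delta^u(z)\to V$, define $f_*S$ on $\Delta^u(fz)$ by
\[
f_*S(fw)=M(w)S(w)+M_0(w).
\]

\begin{lemma}\label{bounded}
Let $(L_w)_{w\in\Lambda}$ be a continuous family of seminorms on $V$. Assume that no nonzero holomorphic map $S:\Delta^u(z)\to V$, $z\in\Lambda$, satisfies $L_w(S(w))=0$ for all $w\in\Lambda\cap\Delta^u(z)$ near $z$. Then for every $C_1$ there is $C_2$ with the following property. If $S$ is holomorphic and bounded on $\Delta^u(z)$, and $L_w(f_*^nS(w))\le C_1$ for all $n\ge0$ and $w\in\Lambda\cap\Delta^u(f^nz)$, then
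\[
\sup\|f_*^nS\|\le2^{-n}\sup\|S\|+C_2,\qquad n\ge0.
\]
\end{lemma}

\begin{proof}
For every $\eta>0$ there is $C_\eta$ such that the bound $L_w(S(w))\le C_1$ on $\Lambda\cap\Delta^u(z)$ implies
\[
\sup_{\alpha_z(r_0\D)}\|S\|\le\eta\sup_{\Delta^u(z)}\|S\|+C_\eta .
\]
Otherwise, divide a sequence of counterexamples by their suprema, which tend to infinity. By Montel's theorem a subsequence converges to a nonzero map on a limit disc. By the local product structure, this map is annihilated by $L_w$ near the centre, which is excluded. Taking $\eta$ small and using (H1), we obtain $\sup\|f_*S\|\le\frac12\sup\|S\|+C$. It remains to iterate.
\end{proof}

\section{Continuation along a homoclinic orbit}\label{continuation}

\begin{proposition}\label{extension}
Let $q$ be a transverse homoclinic point of $p$. Let $H$ be a biholomorphism defined on a neighbourhood of $\Sigma_q$, with $H\circ f=g\circ H$ near $\Sigma_q$. Then $H$ coincides near $\Sigma_q$ with a polynomial automorphism.
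\end{proposition}

The maps $f$ and $g$ have the same Jacobian. Replacing them by their inverses if necessary, we assume $|J|\ge1$, and we put both in H\'enon form.

Let $X$ be the connected component of the germ $\tilde p=H_p$ in the space of germs of holomorphic maps from $\C^2$ to $\C^2$. Let $\pi_1,\pi_2:X\to\C^2$ be the source and target maps. Then $(X,\pi_1)$ is the domain of existence of $H_p$. It is a Stein manifold by the theorems of Cartan--Thullen and Oka \cite{JP}.

The rule $\varphi\mapsto g\circ\varphi\circ f^{-1}$ defines an automorphism $F$ of $X$ with $\pi_1F=f\pi_1$ and $\pi_2F=g\pi_2$. The point $\tilde p$ is a saddle of $F$, and $\tilde q=H_q\in X$ is a transverse homoclinic point. Let $\tilde\sigma:\C\to X$ be the lift of $\sigma^s$ through $\tilde p$. We write $G_1^\pm=G^\pm\circ\pi_1$ and $G_2^\pm=G_g^\pm\circ\pi_2$, and we lift Lebesgue measure by $\pi_1$.

\begin{lemma}\label{Liouville}
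A holomorphic function $\phi$ on $X$ is constant in each of the following cases:
\begin{enumerate}
\item[(1)] $\phi\circ\tilde\sigma$ is constant.
\item[(2)] $\sup_{n\ge0}\int_{F^{-n}B}|\phi|^2<\infty$ for some ball $B$ around $\tilde p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\phi\circ\tilde\sigma=0$ and $\phi\not\equiv0$. Take coordinates at $\tilde p$ in which the unstable manifold is $\{y=0\}$, and write $\phi=y^k\phi_1$ with $\phi_1(x,0)\not\equiv0$. The curve $\tilde\sigma$ crosses $\{y=0\}$ transversally at the points $F^{-n}\tilde q$, so $\phi_1$ vanishes at them. These points tend to $\tilde p$, which is a contradiction.

(2) We have $\int_B|\phi\circ F^{-n}|^2\le C|J|^{2n}$. Hence $|\phi\circ F^{-n}|\le C|J|^n$ on a smaller ball. The entire function $\phi\circ\tilde\sigma$ therefore has polynomial growth, and it is a polynomial. The points $F^{-n}\tilde q$ tend to $\tilde p$, while their parameters on $\tilde\sigma$ tend to infinity. So this polynomial is constant, and (1) applies.
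\end{proof}

The Jacobian of a germ is an $F$-invariant function on $X$, so it is constant by (1). Thus $\pi_2$ is a local biholomorphism, and $\pi_2^*\Omega$ is a constant multiple of $\pi_1^*\Omega$. Put
\[
O^\pm=\{G_1^\pm>0\}\cap\{G_2^\pm>0\}.
\]

\begin{lemma}\label{foliations}
One has $\partial G_1^\pm\wedge\partial G_2^\pm=0$ on $O^\pm$.
\end{lemma}

\begin{proof}
We use the following form of H\"ormander's theorem \cite{Ho,De}. Let $\psi$ be a psh function on a Stein surface, strictly psh on an open set $Y$. Let $\beta$ be a smooth $\bar\partial$-closed $(2,1)$-form with compact support in $Y$ and $\int|\beta|^2e^{-\psi}<\infty$. Then $\beta=\bar\partial w$ for a $(2,0)$-form $w$ with $\int|w|^2e^{-\psi}<\infty$.

Suppose that the conclusion fails at a point of $O^+$. The psh function $\psi_0=(G_1^+)^2+(G_2^+)^2$ is then strictly psh on a coordinate ball $Y=\{|z|<1\}$ around that point. Let $\chi$ be a cut-off function in $Y$, equal to $1$ near $0$. For large $C$, the weight $\psi=C\psi_0+\chi\log|z|^6$ is psh on $X$ and strictly psh on $Y$.

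The $2$-form $\pi_1^*\Omega$ has no zeros, so we obtain a function $w$ with $\bar\partial w=\bar\partial(\chi z_1)$ and $\int|w|^2e^{-\psi}<\infty$. The singularity of $\psi$ forces $w=O(|z|^2)$. Hence $\phi=\chi z_1-w$ is a non-constant holomorphic function with $\int_X|\phi|^2e^{-C\psi_0}<\infty$.

On the other hand, $\psi_0\circ F^{-1}\le\psi_0$, so $\psi_0$ is bounded on $\bigcup_{n\ge0}F^{-n}B$. This contradicts Lemma \ref{Liouville}(2). The argument for $O^-$ is symmetric.
\end{proof}

\begin{lemma}\label{complete}
The lift of $\xi^\pm$ by $\pi_1$ is complete on every component $Z$ of $\{G_1^\pm>0\}$ which meets $O^\pm$.
\end{lemma}

\begin{proof}
We drop the signs. Let $\xi_1$ and $\xi_2$ be the lifts of $\xi$ and $\xi_g$ by $\pi_1$ and $\pi_2$, and let $\tilde\Phi$ be the local flow of $\xi_1$. On $O$ we have $\partial G_1=b\,\partial G_2$ for a holomorphic function $b$. Both forms are closed, so $db\wedge\partial G_2=0$. Hence $\xi_1=a\xi_2$, where $a$ is holomorphic and constant along the orbits.

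For $x\in Z$, consider the power series
\[
E(x,\tau)=\pi_2(\tilde\Phi^\tau x)=\sum_kE_k(x)\tau^k .
\]
If $x\in O$, it equals $\Phi_g^{a(x)\tau}(\pi_2x)$, which is entire in $\tau$ by Lemma \ref{flows}. The psh functions $k^{-1}\log\|E_k\|$ are locally uniformly bounded above on $Z$, and they tend to $-\infty$ on an open set. By the compactness theorem for psh functions, they tend to $-\infty$ locally uniformly on $Z$. Thus $E$ is holomorphic on $Z\times\C$. The identity theorem gives $E(\tilde\Phi^{\tau'}x,\tau)=E(x,\tau+\tau')$ for small $\tau'$.

Let $\varsigma$ be a local inverse of $\pi_1$ through $x$. By the last identity, the germ at $\Phi^\tau(\pi_1x)$ of the map $w\mapsto E(\varsigma(\Phi^{-\tau}w),\tau)$ depends continuously on $\tau\in\C$. It is therefore a lift to $X$ of the whole orbit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extension}]
\textit{The set $O^+$ is not empty.} The automorphism $g$ maps the compact set $\{G_g^+=0,\ G_g^-\le t\}$ onto the smaller set $\{G_g^+=0,\ G_g^-\le t/\deg g\}$, and it does not decrease volume. So $\{G_g^+=0,\ G_g^->0\}$ is a null set. It follows that $G_g^-=0$ on the interior of $\{G_g^+=0\}$, and that the maps $g^{-n}$ form a normal family there.

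In particular, this interior does not meet $W^u(H(p))$. Otherwise, by equicontinuity, an open set would be contained in this curve. Now choose $z$ in the local unstable manifold of $p$ with $G^+(z)>0$. There are points $z'$ close to $z$ with $G_g^+(H(z'))>0$, and their germs belong to $O^+$.

\smallskip
\textit{A point where both lifts are complete.} Fix a large $R$ and put
\begin{gather*}
V=\{|y|>R/2,\ 1/3<|x/y|<3\},\\
V^+=\{|y|>R,\ |x|<2|y|\},\qquad V^-=\{|x|>R,\ |y|<2|x|\}.
\end{gather*}
The set $O^+$ is invariant under $F$ and under the lifted flow $\tilde\Phi_+$. The image by $\pi_2$ of an orbit in $O^+$ is a non-constant entire curve on which $G_g^+$ is constant. So $G_g^-$ is unbounded on it, and there is $\tilde z\in O^+$ with $G_2^-(\tilde z)>0$.

After applying an iterate of $F$, we have $\pi_1\tilde z=(x,y)$ with $|x|\le|y|/4$ and $|y|>2R$. By the maximum principle, $G_2^-$ is positive at $\tilde\Phi_+^{\tau y^2}\tilde z$ for some $|\tau|=1$. By \eqref{flow1} this point lies over $V$, and so it belongs to $O^+\cap O^-$. Let $\tilde V$ be its component in $\pi_1^{-1}(V)$. By Lemma \ref{complete}, both lifted flows are defined for all times at every point of $\tilde V$.

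\smallskip
\textit{Continuation.} The fields $\xi^+$ and $\xi^-$ are independent on $V$. Composing their lifted flows, we get local inverses of $\pi_1$ through all the points of $\tilde V$, on balls whose radii are locally uniform in $V$. So all paths in $V$ can be lifted to $\tilde V$. Choose $\tilde z_0\in\tilde V$ over $z_0=(2R,2R)$.

By \eqref{flow1} and Rouch\'e's theorem, for each $z=(x,y)\in V^+$ there is a unique $\tau(z)$ with $|\tau(z)|<4$ such that $\Phi_+^{\tau(z)y^2}(z)$ lies on the diagonal. This point is in $V$, it depends continuously on $z$, and $\tau(z_0)=0$. A path in $V^+$ starting at $z_0$ can thus be pushed into $V$, lifted to $\tilde V$, and pushed back by $\tilde\Phi_+$. In other words, the germ $\tilde z_0$ can be continued along all paths in $V^+$. By symmetry, the same holds in $V^-$.

The loop $(2R,2Re^{i\theta})$ generates the fundamental group of $V^+$ and is contractible in $V^-$. By the monodromy theorem, the continuation to $V^+$ is single valued. The same is true for $V^-$. Since $V^+\cap V^-$ is connected, we obtain a holomorphic map on $V^+\cup V^-$, which is the complement of a closed bidisc. By Hartogs' theorem it extends to an entire map.

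The germs of this entire map make up $X$, so it agrees with $H$ near $\Sigma_q$. Applying the same argument to $H^{-1}$, we see that it is a biholomorphism of $\C^2$. It conjugates $f$ to $g$, and Theorem \ref{CD} completes the proof.
\end{proof}

\section{Invariant structures}\label{structures}

Let $p$ be a fixed point in a horseshoe $\Lambda$. In this section we exclude two kinds of local structures. Global invariant foliations, and certain foliations defined around the closure of all the saddles, were excluded in \cite{CD2}.

A holomorphic affine connection assigns to each vector $v$ a geodesic $\gamma_v$ with $\dot\gamma_v(0)=v$. A holomorphic line field does the same for the vectors tangent to it. Indeed, parametrize each leaf by the time of the Hamiltonian field of a local first integral; this time is well defined up to affine changes. In both cases $\gamma_{cv}(s)=\gamma_v(cs)$. If the structure is invariant, then $f\circ\gamma_v=\gamma_{Df\,v}$.

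We recall a classical fact due to Hartogs \cite{JP}. Let $G$ be a continuous psh function on $\C^2$, let $M$ be a domain in $\C^k$, and let $\Psi$ be holomorphic near $M\times\{0\}$, with values in $\{G<A\}$. The \textit{radius} $R(m)$ is the supremum of those $r$ for which $\Psi$ extends to a neighbourhood of $\{m\}\times r\overline\D$ with values in $\{G<A\}$. It is a directional distance to the boundary of a pseudoconvex domain. Hence $-\log R$ is psh or identically $-\infty$.

\begin{lemma}\label{Lelong}
Assume that a line field or a connection is given near $p$ and extends invariantly near each $\Sigma_q$, $q\in\Lambda_p$. Let $v(m)$ be a holomorphic family of vectors based near $p$, tangent to the line field in the first case. Let $R$ be the radius of $\Psi(m,s)=\gamma_{v(m)}(s)$ relative to $\{G^+<1\}$. There is $\varepsilon>0$ such that $-\log R$ has Lelong number at least $\varepsilon$ at every $m_0$ for which $v(m_0)\in E^s_q$ with $q\in\Lambda_p$.
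\end{lemma}

\begin{proof}
Let $L>1$ be a Lipschitz constant for the tangent map of $f$ near the zero vector at $p$. The $n$-th iterate of $v(m_0)$ is within $O(|\mu|^n)$ of that vector. If $L^n|m-m_0|\le|\mu|^n$ and $n$ is large, the same holds for $v(m)$. The curve $\gamma_{Df^nv(m)}(s)$ is then defined and stays near $p$ for $|s|\le c|\mu|^{-n}$. Applying $f^{-n}$, which decreases $G^+$, we get $R(m)\ge c|\mu|^{-n}$. Hence $R(m)\ge c'|m-m_0|^{-\varepsilon}$ with $\varepsilon=\log|\mu|^{-1}/\log(L/|\mu|)$. Only $c$ and $c'$ depend on $m_0$.
\end{proof}

\begin{proposition}\label{nofoliation}
Let $z\in\Lambda$. No non-empty relatively open part of the graph
\[
\{(w,E^s_w):w\in\Lambda\cap\Delta^u(z)\}\subset\Delta^u(z)\times\mathbb P^1
\]
is contained in an analytic curve. The same holds for $E^u$ along stable discs.
\end{proposition}

\begin{proof}
Suppose the contrary. The graph is locally a Cantor set, whereas a curve has only countably many singular points, branch points and vertical components. So $E^s$ extends holomorphically along some small unstable disc that meets $\Lambda$. This disc contains a point of $\Lambda$ with dense forward orbit.

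Consider the projection onto the tangent line of the disc along this extension of $E^s$. It is a holomorphic matrix function, it transforms linearly under $f$, and its values on $\Lambda$ are uniformly bounded. By Lemma \ref{bounded} and Montel's theorem, the projection extends holomorphically, with a uniform bound, along every unstable disc of $\Lambda$. Hence the slope of $E^s$ has bounded holomorphic extensions along the unstable discs near $p$. Along stable discs this is obvious. By Lemma \ref{interpolation} and Remark \ref{transport}, $E^s$ extends to a holomorphic line field, invariant near each $\Sigma_q$.

Let $x$ be its first integral near $p$ with $x(\sigma^u(t))=t$, and let $\eta$ be the Hamiltonian field of $x$. Apply Lemma \ref{Lelong} to the vectors $\eta(\sigma^u(t))$, with $t$ in a small disc. Infinitely many points, accumulating at $0$, have Lelong number at least $\varepsilon$. So $R\equiv\infty$. Thus $\Psi(t,\cdot)$ is entire and $G^+$ is bounded on it, which implies
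\[
G^+(\Psi(t,s))=G^+(\sigma^u(t)).
\]

Choose a smaller disc $T$ on which the right-hand side is positive. Near $\sigma^u(T)$ the function $G^+$ depends only on $x$, so $\xi^+=c(x)\eta$. It follows that $\Psi(t,s)=\Phi_+^{s/c(t)}(\sigma^u(t))$ for $t\in T$.

Let $R_A$ be the radius of $\Psi$ relative to $\{G^-<A\}$. For large $A$, the superharmonic function $\log R_A$ is non-negative on a fixed disc centred at $0$ and containing $T$. By \eqref{flow2}, it is at least $c_1\sqrt A$ on $T$. The mean value inequality gives $\log R_A(0)\ge c_2\sqrt A$.

On the other hand, $\Psi(0,\cdot)$ is a linear reparametrization of $\sigma^s$, and $G^-(\sigma^s(\mu^{-n}s))=d^nG^-(\sigma^s(s))$. Therefore $\log R_A(0)=O(\log A)$, which is a contradiction.
\end{proof}

\begin{proposition}\label{noconnection}
No holomorphic affine connection defined near $p$ extends invariantly near every $\Sigma_q$, $q\in\Lambda_p$.
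\end{proposition}

\begin{proof}
Take coordinates at $p$ whose axes are the invariant manifolds. Apply Lemma \ref{Lelong} to the vectors $m\partial_x+\partial_y$ based at $(t,0)$, where $t$ is small and $m\in\C$.

Suppose that $R\not\equiv\infty$. By Siu's theorem \cite{Si}, the points where the Lelong number of $-\log R$ is at least $\varepsilon$ form a proper analytic subset. This subset contains the graph of $E^s$ over $\Lambda_p$, hence over $\Lambda$. That is excluded by Proposition \ref{nofoliation}.

So $R\equiv\infty$. The geodesics from $p$ in the directions $m\partial_x+\partial_y$ are then entire curves on which $G^+$ is bounded, and hence zero. They fill a dense subset of a neighbourhood of $p$. Thus $G^+=0$ near $p$, which is false.
\end{proof}

\section{Multiplier expansions}\label{multipliers}

The multipliers of orbits shadowing a homoclinic orbit are a classical source of invariants \cite{EvS,JX,DKL,CD2}. Our alternative between recovering the geometry and finding a regular invariant structure is modelled on the template arguments of Tsujii and Zhang \cite{TZ} and of Gogolev, Leguil and Rodriguez Hertz \cite{GLR}.

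We say that points $p_N=f^N(p_N)$ \textit{shadow} a homoclinic point $q$ if $p_N\to q$ and the following holds: for each $\eta>0$ there is $k$ such that, for large $N$, the points $f^j(p_N)$ with $k\le j\le N-k$ are $\eta$-close to $p$. This notion is topological. In a horseshoe, every homoclinic point is shadowed.

\begin{lemma}\label{trace}
If $p_N$ shadow $q$, then $\lambda^{-N}\operatorname{tr}Df^N(p_N)\to\cD(q)$. Transversality of $q$ is not required.
\end{lemma}

\begin{proof}
Work in the basis $\dot\sigma^u(0),\dot\sigma^s(0)$. Along an orbit segment which stays $\eta$-close to $p$, the sum of the distances to $p$ is $O(\eta)$. So the product of the matrices $\lambda^{-1}Df$ along $n$ such points is $\operatorname{diag}(1,(\mu/\lambda)^n)+O(\eta)$.

In particular, the matrices $Q_k=\lambda^{-2k}Df^{2k}(f^{-k}q)$ are bounded, and
\[
\lambda^{-N}\operatorname{tr}Df^N(p_N)=(Q_k)_{11}+O(\eta)+o(1).
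\]
Write $q=\sigma^u(t)=\sigma^s(s)$. Then $Q_k\dot\sigma^u(\lambda^{-k}t)=\dot\sigma^u(\lambda^kt)$. Pair this identity with $\dot\sigma^s(\mu^ks)$ by means of $\Omega$, and let $k\to\infty$. We obtain $(Q_k)_{11}\to\cD(q)$.
\end{proof}

By uniform hyperbolicity, we can fix $K\ge3$ such that
\begin{equation}\label{K}
\max(|\lambda|^{-1},|\mu|)^K<|\mu/\lambda|^2
\end{equation}
for the multipliers of every periodic point of $\Lambda$. We call a monomial $x^ky^l$ \textit{resonant} if $\lambda^k\mu^l=1$ and $1\le\min(k,l)<K$. A periodic point is resonant if it has such a monomial.

At a fixed point $p$ there is a holomorphic chart, onto a neighbourhood of $\overline\D^2$, in which
\begin{equation}\label{normal}
f(x,y)=(\lambda x\rho_1,\mu y\rho_2),\qquad\rho_i=1+\text{resonant monomials}+O(x^Ky^K).
\end{equation}
This is the Poincar\'e--Dulac reduction along the axes. One straightens the invariant manifolds and removes from the $\rho_i$ first the terms $y^l\varphi(x)$ with $l<K$, and then the terms $x^k\varphi(y)$ with $k<K$. Apart from linearizing $f$ on the axes, each step solves $\mu^l\chi(\lambda x)-\chi(x)=\varphi(x)$ or its analogue. This equation has a convergent solution up to at most one monomial.

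We may assume that $\sigma^u(t)=(t,0)$ and $\sigma^s(s)=(0,s)$. By invariance, the density of $\Omega$ in this chart is constant on the axes.

Let $q=(0,s)$ and $\hat q=(t,0)$ be points of $\Lambda_p\setminus\{p\}$ close to $p$. The unstable leaf through $q$ is a graph $y=a(x)$. The stable leaf through $\hat q$ is parametrized by an affine reparametrization of $\sigma^s$,
\[
\psi(\zeta)=\bigl(\psi^1(\zeta),\psi^2(\zeta)\bigr)=\Bigl(t+m\zeta+\frac\kappa2\zeta^2+\cdots,\ \zeta+\frac\nu2\zeta^2+\frac e6\zeta^3+\cdots\Bigr).
\]
We regard $m,\kappa,\nu,e$ as functions of $\hat q$. By Proposition \ref{nofoliation}, $m$ is not a polynomial in $t$, and $\dot a(0)\ne0$ for some $q$.

The curve $\psi_n(\zeta)=f^{-n}\psi(\mu^n\zeta)$ crosses the graph of $a$ at a point $z_n\in\Lambda_p$, and $z_n\to q$. Along $\psi_n$ we have $\dot\sigma^s=\cD(\hat q)\dot\psi_n$. Along the graph, $\dot\sigma^u$ is a multiple of $(1,\dot a)$, and the factor equals $\cD(q)$ at $q$. Therefore
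\begin{equation}\label{Theta}
\Theta_n:=\frac{\cD(z_n)}{\cD(q)\cD(\hat q)}=W(x)\bigl(\dot\psi_n^2-\dot a(x)\dot\psi_n^1\bigr)\quad\text{at }z_n,
\end{equation}
where $W$ is a holomorphic function which depends only on $q$, and $W(0)=1$.

Write $u=\lambda^{-n}$ and $v=\mu^n$. By induction on $j\le n$, the point $f^{-j}\psi(\mu^n\zeta)$ satisfies $|x|\le2|\lambda|^{-j}$ and $|y|\le2|\mu|^{n-j}$ when $n$ is large. By \eqref{K}, the remainder in \eqref{normal} contributes only $o(|uv|^2)$. If $p$ is not resonant, we thus have, locally uniformly in $\zeta\in\D$,
\begin{equation}\label{model}
\psi_n(\zeta)=\bigl(u\,\psi^1(v\zeta),\ v^{-1}\psi^2(v\zeta)\bigr)+o(|uv|^2).
\end{equation}

\begin{lemma}\label{nonresonant}
If $J$ is not a root of unity, $\Lambda$ contains a non-resonant periodic point.
\end{lemma}

\begin{proof}
Suppose that all periodic points are resonant, and make one of them into a fixed point $p$, with resonant monomial $x^{k_0}y^{l_0}$. Every resonant pair $(k,l)$ has $k\neq l$, because $J$ is not a root of unity. Hence $|\lambda\mu|\ne1$. Replacing $f$ by $f^{-1}$ if necessary, we assume $|\mu|<|\lambda|^{-1}$. By uniform hyperbolicity, only finitely many pairs $(k,l)$ occur in $\Lambda$.

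Let $p_N$ shadow $q\in\Lambda_p\setminus\{p\}$. Its multipliers are $\lambda_N\sim\lambda^N\cD(q)$ and $(\lambda\mu)^N/\lambda_N$. So there is a pair $(k,l)$ such that $(\lambda^k\mu^l)^N\cD(q)^{k-l}\to1$ along a subsequence. This forces $k/l=k_0/l_0$, hence $(\lambda^k\mu^l)^{l_0}=1$ and $\cD(q)^{(k-l)l_0}=1$. Thus $\cD$ takes finitely many values on $\Lambda_p$. Since $\Theta_n\to1$, we conclude that $\Theta_n=1$ for large $n$.

Along the orbit segment defining $\psi_n(\zeta)$, a resonant monomial $x^ky^l$ equals $t^k(v\zeta)^l(1+O(n|v|))$. At most one of them has $l=1$. Hence
\[
\psi_n(\zeta)=\Bigl(u(t+vm_n\zeta),\ \zeta+\frac{v\nu_n}2\zeta^2\Bigr)+O(n^2|v|^2),
\]
where $m_n-m$ and $\nu_n-\nu$ are $n$ times fixed polynomials in $t$. Substitution in \eqref{Theta} gives
\[
1=W(ut)\bigl(1+v\nu_na(ut)\bigr)+uv\,m_n(\dot Wa-W\dot a)(ut)+o(|uv|).
\]
The term of order $u$ shows that $\dot W(0)=0$. Therefore
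\[
W(ut)-1+v\nu_n\bigl(s+\dot a(0)ut\bigr)-uv\,\dot a(0)m_n=o(|uv|).
\]

Fix $q$ with $\dot a(0)\ne0$, and a large integer $k$. Let $\ell$ be any finite linear combination of evaluations at points $\hat q$ which annihilates the polynomials in $t$ of degree at most $k$. Applying it, we get
\[
vs\,\ell(\nu)+uv\,\dot a(0)\,\ell(t\nu-m)=o(|uv|).
\]
So $\ell(\nu)=\ell(t\nu-m)=0$ for all such $\ell$. Then $\nu$ and $t\nu-m$ are polynomials in $t$, and so is $m$. This is a contradiction.
\end{proof}

At a non-resonant point we shall use the following observation. Let $E(u,v)$ be holomorphic near $0$, with $E(\lambda^{-n},\mu^n)=o(|\mu/\lambda|^{2n})$. Then
\begin{equation}\label{separate}
\text{the coefficient of }u^jv^k\text{ in }E\text{ is zero for }0\le j,k\le2 .
\end{equation}
Indeed, distinct geometric sequences are asymptotically independent, and an equality between $\lambda^{-j}\mu^k$ and another such product would be a resonance.

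\begin{proposition}\label{nonlinear}
If $p$ is not resonant, then $\nu(\hat q)\ne0$ for some $\hat q$.
\end{proposition}

\begin{proof}
Suppose that $\nu\equiv0$. Given $q$, let $T=(T^1,T^2)$ be the expression in the chart of a negative iterate of $f$ which sends $q$ to a point of the $x$-axis near $p$. It maps the graph of $a$ into this axis. Since $\nu=0$ at $T(z_n)$, the function $\varphi=T^2$ satisfies
\begin{equation}\label{relation}
\frac{d^2}{d\zeta^2}\varphi(\psi_n(\zeta))=0\quad\text{at }z_n,\qquad\text{for all $\hat q$ and all large }n.
\end{equation}

Let $\varphi$ be any holomorphic function near $q$ with this property. By \eqref{model} and \eqref{separate}, modulo $(u^3,v^3)$ we have
\begin{equation}\label{expansion}
\varphi_{yy}(1+v^2e\zeta^2)+2\varphi_{xy}(uvm+uv^2\kappa\zeta)+u^2v^2m^2\varphi_{xx}+uv^2\kappa\varphi_x+v^2e\zeta\varphi_y\equiv0 .
\end{equation}
Here everything is evaluated at the point where the curve in \eqref{model} crosses the graph of $a$. The abscissa of that point is $u(t+O(v))$, and its parameter is $\zeta=s+O(u)+O(v)$.

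The terms without $v$ show that $\varphi_{yy}=O(x^3)$ on the graph. So the first summand of \eqref{expansion} can be dropped. The terms linear in $v$, for some $\hat q$ with $m\ne0$, show that $\varphi_{xy}=O(x^2)$ on the graph. So the second summand can be dropped too, for every $\hat q$.

Now take $\varphi=T^2$, for a point $q$ with $\dot a(0)\ne0$. Both $\varphi_x(q)$ and $\varphi_y(q)$ are nonzero. The coefficient of $v^2$ gives $e\equiv0$, and then the coefficient of $uv^2$ gives $\kappa\equiv0$.

Thus $\ddot\psi(0)=0$ for all $\hat q$. Consequently, for every $q$, both components of $T$ satisfy \eqref{relation}. For each of them, the preceding argument gives $\varphi_{yy}(q)=\varphi_{xy}(q)=0$, and the coefficient of $u^2v^2$ gives $\varphi_{xx}(q)=0$. We have proved that
\begin{equation}\label{flat}
D^2T(q)=0 .
\end{equation}

By \eqref{normal}, $D^2f=0$ at the points of both axes. So the flat connection of the chart, restricted to the axes, extends by invariance along the whole of $W^u(p)$ and $W^s(p)$. Let $\Gamma^u$ and $\Gamma^s$ be the Christoffel symbols of these extensions in the standard coordinates of $\C^2$. They are holomorphic along the respective curves, and they transform by an affine rule as in Lemma \ref{bounded}. By \eqref{flat}, $\Gamma^u=\Gamma^s$ on $\Lambda_p$.

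Let $w\in\Lambda_p$, and let $\gamma$ be an affine reparametrization of $\sigma^s$ with $\gamma(0)=w$ and $\|\dot\gamma(0)\|=1$. It is a geodesic of $\Gamma^s$. Hence
\[
\Gamma^u(w)(\dot\gamma(0),\dot\gamma(0))=-\ddot\gamma(0).
\]
This vector is bounded uniformly in $w$. To see it, apply Bieberbach's inequality to the univalent function obtained by composing $\gamma^{-1}$ with the parametrization of $\Delta^s(w)$ given by (H1).

Define $L_w(\Gamma)=\|\Gamma(\eta,\eta)\|$, where $\eta$ is a unit vector in $E^s_w$. These seminorms satisfy the hypothesis of Lemma \ref{bounded}, by Proposition \ref{nofoliation}. Applying that lemma from discs arbitrarily close to $\Delta^u(p)$ in $W^u(p)$, we find that $\Gamma^u$ is uniformly bounded on the discs $\Delta^u(z)$, $z\in\Lambda_p$. In particular, $\Gamma^s$ is bounded on $\Lambda_p$. The same lemma, for $f^{-1}$ and a norm, bounds $\Gamma^s$ on the discs $\Delta^s(z)$.

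Lemma \ref{interpolation} and Remark \ref{transport} now produce a holomorphic connection which is invariant near each $\Sigma_q$. This contradicts Proposition \ref{noconnection}.
\end{proof}

We say that the conjugacy $h$ is \textit{linear} at a fixed point $p$ if $p$ and $h(p)$ have the same multipliers and, after rescaling $\sigma_g^u$ and $\sigma_g^s$,
\[
h(\sigma^u(t))=\sigma_g^u(t),\qquad h(\sigma^s(s))=\sigma_g^s(s)
\]
whenever $\sigma^u(t)$, respectively $\sigma^s(s)$, belongs to $\Lambda$.

\begin{proposition}\label{linear}
Under either hypothesis of Theorem \ref{main}, $h$ is linear at a fixed point of some iterate of $f$.
\end{proposition}

\begin{proof}
Assume (i). By Lemma \ref{nonresonant}, after passing to an iterate we have a non-resonant fixed point $p$. Then $h(p)$ is non-resonant too. By Lemma \ref{trace}, $\cD(q)=\cD_g(h(q))$ for all $q\in\Lambda_p$. Since $h$ preserves the local product structure, the sequences $\Theta_n$ attached to $(q,\hat q)$ and to $(h(q),h(\hat q))$ coincide for large $n$.

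By \eqref{Theta} and \eqref{model}, $\Theta_n=\Theta(u,v)+o(|uv|^2)$, where $\Theta$ is holomorphic near $0$. For $u=0$ the crossing point is given by $\psi^2(v\zeta)=vs$, so
\[
\Theta(0,v)=\dot\psi^2(v\zeta)=1+s\nu v+O(v^2).
\]
By \eqref{separate}, we get $s(q)\,\nu(\hat q)=s'(h(q))\,\nu'(h(\hat q))$. Fix $\hat q$ with $\nu(\hat q)\ne0$, which exists by Proposition \ref{nonlinear}. Then $s'(h(q))$ is a constant multiple of $s(q)$. By density and invariance, this holds on all of $\Lambda\cap W^s(p)$. The same argument for $f^{-1}$ gives the statement on $W^u(p)$.

Assume (ii), with $p$ fixed. Let $\sigma^u(t)\in\Lambda$ with $t\ne0$, and write $h(\sigma^u(t))=\sigma_g^u(t')$. Apply $f^{-n}$ and use the differentiability of $h$ at $p$. We obtain
\[
(\lambda/\lambda')^n\,t'\,\dot\sigma_g^u(0)\longrightarrow t\,A\dot\sigma^u(0)\ne0 .
\]
Hence $\lambda'=\lambda$, and $t'/t$ does not depend on $t$. The stable direction is treated in the same way.
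\end{proof}

\begin{proposition}\label{polynomial}
If $h$ is linear at $p$, then $h$ is the restriction to $\Lambda$ of a polynomial automorphism which conjugates $f$ to $g$.
\end{proposition}

\begin{proof}
The map $h^u=\sigma_g^u\circ(\sigma^u)^{-1}$ is a holomorphic extension of $h$ along $W^u(p)$. We claim that it is uniformly bounded on the discs $\alpha_z(r\D)$, $z\in\Lambda_p$, for some $r>0$.

The functions $k_1=(\sigma^u)^{-1}\circ\alpha_z$ and $k_2=(\sigma_g^u)^{-1}\circ\alpha'_{h(z)}$ are univalent on $\D$, and $k_1(0)=k_2(0)$. By (H2), compactness and the uniform continuity of $h$, there are $\zeta_1,\zeta_2$ with
\[
k_1(\zeta_1)=k_2(\zeta_2),\qquad c\le|\zeta_1|\le1/2,\qquad|\zeta_2|\le1/2,
\]
where $c>0$ does not depend on $z$. Koebe's growth theorem gives $|\dot k_1(0)|\le8|\dot k_2(0)|/c$. Together with the one-quarter theorem, it then gives $k_1(r\D)\subset k_2(\D)$ for $r<c/128$. So $h^u$ maps $\alpha_z(r\D)$ into the local unstable manifold of $h(z)$, which proves the claim. The same holds along stable discs.

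By Lemma \ref{interpolation}, $h$ extends to a holomorphic germ $H$ at $p$. This germ is invertible, because it agrees with $\sigma_g^u\circ(\sigma^u)^{-1}$ and $\sigma_g^s\circ(\sigma^s)^{-1}$ on the two axes. By Remark \ref{transport}, it extends to a conjugacy near $\Sigma_q$ for any $q\in\Lambda_p\setminus\{p\}$. This conjugacy is locally invertible and injective on $\Sigma_q$, so it is a biholomorphism near $\Sigma_q$.

By Proposition \ref{extension}, $H$ is a polynomial automorphism. It agrees with $h$ on $\Lambda_p$ by invariance, and hence on $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Propositions \ref{linear} and \ref{polynomial} to an iterate $f^k$ and to the mixing component of $\Lambda$ which contains $p$. This component is open in $\Lambda$. If $\Lambda$ is mixing, the component is $\Lambda$. Then $H\circ f=g\circ H$ on $\Lambda$, and hence on $\C^2$ by (H2).
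\end{proof}

\section{Real plane considerations}\label{realsection}

To deduce Theorem \ref{real} we have to remove the iterate.

\begin{lemma}\label{roots}
Let $f$ and $g$ be polynomial automorphisms of $\R^2$ which are topologically conjugate on $\R^2$. If $f$ is loxodromic and $f^n=g^n$ for some $n\ge1$, then $f=g$.
\end{lemma}

\begin{proof}
Write $f=e_r\circ\cdots\circ e_1$ in real H\'enon form, and extend the sequence $(e_j)$ periodically. Put $\theta_0=\mathrm{id}$ and $\theta_j=e_j\circ\theta_{j-1}$ for $j\in\Z$.

The automorphism group acts on the Bass--Serre tree of Jung's amalgamated product \cite{La}. If $\mathcal A$ is the affine group, the vertices $\theta_j^{-1}\mathcal A$ lie on the axis of $f$. Since $g^n=f^n$, the map $g$ has the same axis and translates it by the same amount. So $s=f^{-1}g$ fixes these vertices. This means that all the maps $s_j=\theta_js\theta_j^{-1}$ are affine.

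The first component of the identity $s_{j+1}e_{j+1}=e_{j+1}s_j$ shows that
\[
s_j(x,y)=(\alpha_jx+\beta_j,\ \alpha_{j+1}y+\beta_{j+1}).
\]
The second component reads
\[
\alpha_{j+2}(P_{j+1}(y)-a_{j+1}x)+\beta_{j+2}=P_{j+1}(\alpha_{j+1}y+\beta_{j+1})-a_{j+1}(\alpha_jx+\beta_j).
\]
Hence $\alpha_{j+2}=\alpha_j=\alpha_{j+1}^{\deg P_{j+1}}$. As the $\alpha_j$ are real, they are all equal to $1$ or all equal to $-1$.

In the first case $P_j(y+\beta_j)-P_j(y)$ is constant. So $\beta_j=0$ for all $j$, and $f=g$. In the second case $d$ is odd, and $g=f\circ s$ satisfies \eqref{form} with $-c$ in place of $c$. We exclude this case by computing the total fixed point index, which is invariant under topological conjugacy \cite{Do}.

Let $f$ be any real automorphism satisfying \eqref{form} with $d$ odd. Consider the field $f(z)-z$ on the boundary of a large square $\max(|x|,|y|)=T$. On the horizontal sides its second component has the sign of $cy$. Suppose that this component vanishes at a point of a vertical side, so that $f(x,y)=(x_1,y)$. Then $|x_1|<T$, since otherwise \eqref{form} for $f^{-1}$ would give $|x|>T$. So on the vertical sides the field avoids the ray spanned by $(x,0)$.

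The linear field $(-x,cy)$ has the same two properties, and hence the same winding number. The index of $f$ is therefore $-\operatorname{sign}c$, and the index of $g$ is $\operatorname{sign}c$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
By Katok's theorem \cite{Ka}, an iterate of $f$ has a real saddle fixed point $p$ with a real transverse homoclinic point $q$. In case (a), $h(q)$ is a transverse homoclinic point of the saddle $h(p)$.

In case (b), the sign of a multiplier records whether the two branches of the corresponding invariant curve are exchanged. So $h$ preserves the signs, and hence the multipliers, of all real saddles. Lemma \ref{trace} gives $\cD_g(h(q))=\cD(q)\ne0$, and again $h(q)$ is transverse.

Let $\Lambda\subset\R^2$ be a horseshoe of the iterate which contains $\Sigma_q$ and lies in a small neighbourhood of it. Then $h(\Lambda)$ lies in a small neighbourhood of $\Sigma_{h(q)}$, so it is hyperbolic, and it is a horseshoe. Hypothesis (ii) of Theorem \ref{main} holds in case (a), and hypothesis (i) holds in case (b). We obtain a polynomial automorphism $H$ with $H\circ f^n=g^n\circ H$ for some $n$, and $H=h$ on an open subset of $\Lambda$.

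By (H2), $H$ coincides with $z\mapsto\overline{H(\bar z)}$, so it is real. Lemma \ref{roots}, applied to $f$ and $H^{-1}gH$, gives $H\circ f=g\circ H$. If $h$ is real-analytic, (H2) also shows that $h=H$ near a point of $\Lambda$, and hence on $\R^2$.
\end{proof}

A $C^\infty$ conjugacy need not itself be polynomial, since it can be modified along the orbit of a small wandering disc. The assumption on the Jacobian in Theorem \ref{main}(i) and Theorem \ref{real}(b) enters only through Lemma \ref{nonresonant}. When $J=1$, every saddle is resonant and the terms in $u$ and $v$ cannot be separated. So area-preserving maps are covered by our results on differentiable conjugacies, but not by those on multipliers. We do not know the answer to the following question.

\medskip

\noindent\textbf{Question.} Does Theorem \ref{main}(i) remain true when $J$ is a root of unity?

\end{document}
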